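\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{lma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exl}[Thm]{Example}
\newtheorem{Prob}[Thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}

\title[Nuclear dimension and partial actions of abelian groups]{The Nuclear Dimension of Crossed Products by Partial Actions of Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

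\begin{document}

\begin{abstract}
We compute the nuclear dimension of the crossed product by an arbitrary partial action of a finitely generated abelian group on a finite dimensional, second countable, locally compact Hausdorff space $X$. Unless the crossed product is AF, it is the maximum of $1$ and the numbers $\dim(X_k)+k$, where $X_k$ is the set of points with discrete orbit and stabilizer of rank $k$. In particular it is at most $\dim(X)+1$ for every partial automorphism, and at most $\dim(X)+d$ for every partial action of $\Z^d$. This proves a conjecture of Geffen in sharp form. For global actions of these groups, it replaces the bounds of Hirshberg and Wu by the exact value.
\end{abstract}
\maketitle

\section{Introduction}

Elliott's program seeks to classify simple separable nuclear $C^*$-algebras by $K$-theory and traces. Some regularity has to be assumed for this, and the right hypothesis has proved to be finiteness of the nuclear dimension of Winter and Zacharias \cite{WZ}. For simple algebras this dimension takes only the values $0$, $1$ and $\infty$ \cite{CETWW, CE}. In general it takes every value, since it extends covering dimension, and it is hard to compute. Even for the Toeplitz algebra the answer took about a decade \cite{BW}.

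Crossed products have been a test case from the start.

\begin{Prob}[cf.\ {\cite[Problem~9.4]{WZ}}]
Which dynamical systems have a crossed product of finite nuclear dimension, and what is its value?
\end{Prob}

For homeomorphisms of a finite dimensional space $X$, finiteness was proved first in the minimal case \cite{TW, HWZ} and then in the free case \cite{Sz}. Hirshberg and Wu removed freeness, with the bound $2\dim(X)^2+6\dim(X)+4$ \cite{HW1}. They later proved finiteness for all global actions of finitely generated virtually nilpotent groups \cite{HW2}. For algebras with no elementary subquotient, the recent preprint \cite{OA} improves finiteness to the bound $1$. That hypothesis excludes periodic and wandering points.

Partial actions \cite{Ex} give many more algebras, among them the Toeplitz algebra and all AF algebras. Their nuclear dimension was studied by Geffen \cite{Ge}. She treated partial actions of finite cyclic groups and globalizable partial actions of $\Z$, as well as partial automorphisms which are minimal, or act on a zero-dimensional space, or act on certain one-dimensional spaces. She conjectured that finite dimensionality of $X$ alone should suffice for partial automorphisms. Versions twisted by vector bundles are considered in \cite{Ke}.

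We prove this conjecture and determine the exact value, for all finitely generated abelian groups. Given a partial action $\theta$ of such a group on $X$, let $X_k$ be the set of points whose orbit is discrete in the relative topology and whose stabilizer has rank $k$. Put
\[
t(\theta)=\max\{\dim(X_k)+k : X_k\neq\emptyset\},
\]
and $t(\theta)=0$ if there is no discrete orbit.

\begin{Thm}\label{t:Main}
Let $\theta$ be a partial action of a finitely generated abelian group $G$ on a second countable locally compact Hausdorff space $X$ of finite covering dimension. Then
\[
t(\theta)\leq\dimnuc(C_0(X)\rtimes_\theta G)\leq\max\{1,t(\theta)\}.
\]
Thus the nuclear dimension equals $\max\{1,t(\theta)\}$, unless the crossed product is AF.
\end{Thm}

The paper is arranged as follows. Section~\ref{s:Pre} contains background and the easy lower bound.

In Section~\ref{s:Moves} we introduce \emph{moves}. A move replaces one approximation problem by another without increasing the number of colours. It reuses colours, in the spirit of \cite{BW, GT} and of the saturated unions of \cite{BD}. It also absorbs an error term by a unitary conjugation, which is closely related to the twisted partitions of unity of Guo, Li, Zhang and Zhu \cite{GLZZ}.

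In Section~\ref{s:Castles} we cover $X$ by arbitrarily deep castles, whose number does not depend on the depth. We use the ``nearsighted stabilizers'' of \cite{HW2} and iterated ball carving as in \cite{GMRS}; see also \cite{BY, AB}.

Section~\ref{s:Finite} constructs a move which cuts one column of a castle into bounded pieces. As in \cite{GLZZ}, boundary points are matched with interior points of the same local type. To avoid an extra colour, we place the interior points in approximate direct summands, which come from quasidiagonality.

Section~\ref{s:Rec} provides the weights for a second move, which removes the pieces. Here recurrence is used to discard all dimension beyond $t(\theta)$.

In Section~\ref{s:General} we prove Theorem~\ref{t:Main}. Every move creates a harder problem, which calls for deeper castles. The main point is that both the number of moves and their complexity can be bounded before the castles are chosen.

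Section~\ref{s:Cor} specializes to partial automorphisms and gives examples.

Finite dimensionality of $X$ cannot be omitted, because of the minimal homeomorphisms of Giol and Kerr \cite{GK}. We do not know a corresponding formula for virtually nilpotent groups, as our proof uses commutativity throughout.

\section{Preliminaries}\label{s:Pre}

We refer to \cite{Ex} for partial actions. The group $G$ is finitely generated, abelian, of rank $d$, and written additively. We write $gx=\theta_g(x)$ for $x\in D_{-g}$. The crossed product is the $C^*$-algebra of the amenable \'etale groupoid
\[
\G=\{(g,x): x\in D_{-g}\}
\]
\cite{Ab}. The arrow $(g,x)$ has source $x$, range $gx$ and \emph{label} $g$. It is a \emph{loop} if $gx=x$. We write $u_g$ for the partial isometry implementing $\theta_g$. Since $G$ is abelian, the stabilizer $G_x$ is constant along orbits. Hence the set $\Fix(H)$ of points fixed by a subgroup $H$ is invariant. It is also locally closed.

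We use the permanence properties of nuclear dimension from \cite{WZ}. We also use the structure theory and functional calculus of order zero maps \cite{WZ0}, and the fact that completely positive contractive (c.p.c.) order zero maps from finite dimensional algebras lift along quotients. The notation $a\approx_\eta b$ means $\|a-b\|\leq\eta$.

The following facts about separable metrizable spaces will be used along with the subspace and countable sum theorems; see \cite{En, Os}.
\begin{enumerate}[label=(D\arabic*)]
\item If $Z\subseteq X$ is nonempty and finite dimensional, then every closed subset of $X$ has arbitrarily small open neighbourhoods $O$ with $\dim(Z\cap\partial O)<\dim(Z)$.
\item Let $Z$ be compact with $\dim(Z)\leq k$. Every open cover of $Z$ is refined by a cover consisting of $k+1$ finite families of disjoint closed sets. The maps $Z\to\R^{k+1}$ which miss $\Z^{k+1}$ form a dense open set.
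\item If $Z$ is nonempty and $\sigma$-compact, then $\dim(Z\times\T^k)=\dim(Z)+k$, and a quotient of $Z$ by a finite group has dimension $\dim(Z)$.
\end{enumerate}
We need three deeper results.

\begin{Thm}[Lin \cite{Lin}]\label{t:Lin}
Two commuting self-adjoint elements of an ultraproduct of finite dimensional $C^*$-algebras lift to commuting self-adjoint sequences.
\end{Thm}

\begin{Thm}[{\cite{TWW} and \cite[Theorem~7.2.5]{BO}}]\label{t:QD}
Let $D$ be a separable unital nuclear $C^*$-algebra which satisfies the UCT and has a faithful tracial state. Suppose that $D$ acts faithfully and unitally on a separable Hilbert space and contains no nonzero compact operator. Then there are finite rank projections which converge strongly to $1$ and asymptotically commute in norm with each element of $D$.
\end{Thm}

\begin{Thm}[\cite{KMR}]\label{t:KMR}
A cocompact action of a supramenable group, such as an abelian group, on a nonempty locally compact Hausdorff space has a nonzero invariant Radon measure.
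\end{Thm}

\begin{Prop}\label{p:Lower}
Each $X_k$ is $\sigma$-compact, and $\dimnuc(C_0(X)\rtimes_\theta G)\geq t(\theta)$.
\end{Prop}

\begin{proof}
For $O$ in a countable base of $X$, let $Z_O$ be the set of $x\in O$ whose orbit meets $O$ only in $x$. It is closed in $O$. On $Z_O$ each condition $g\in G_x$ is open, so $Z_{O,H}=\{x\in Z_O:G_x=H\}$ is locally closed for every subgroup $H$. The set $X_k$ is the union of the countably many $Z_{O,H}$ with $\rank H=k$. The algebra $C_0(Z_{O,H})\otimes C^*(H)$ is a subquotient of the hereditary subalgebra $C^*(\G|_O)$. If nonzero, it has nuclear dimension $\dim(Z_{O,H})+k$. Now apply the sum theorem.
\end{proof}

For the upper bound we may assume that $X$ is compact, by adding a point at infinity which lies in no $D_g$ with $g\neq0$. Until the end of Section~\ref{s:General} we do so, and put
\[
A=C(X)\rtimes_\theta G,\qquad m=\dim(X),\qquad n=\max\{1,t(\theta)\}.
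\]

\section{Colourings and moves}\label{s:Moves}

\begin{Def}\label{d:Col}
Let $F\subseteq A$ be a finite set of contractions. An \emph{$\varepsilon$-colouring} of $F$ consists, for $c=0,\ldots,n$, of a finite dimensional algebra $E_c$, a c.p.c.\ map $\psi_c\colon A\to E_c$, a c.p.c.\ order zero map $\varphi_c\colon E_c\to A$ and a positive contraction $k_c\in A$, such that
\[
\varphi_c\psi_c(a)\approx_\varepsilon k_ca\approx_\varepsilon ak_c,\qquad \sum_ck_ca\approx_\varepsilon a\qquad(a\in F).
\]
\end{Def}

To prove $\dimnuc(A)\leq n$ it suffices to find $\varepsilon$-colourings, for all $\varepsilon>0$, of all finite self-adjoint sets of contractions in $C_c(\G)$.

\begin{Def}\label{d:Move}
Let $F$ be a finite subset of a unital $C^*$-algebra $B$, and let $E$ be finite dimensional. An \emph{$(E,N,\eta,\delta)$-move} for $F$ consists of c.p.c.\ order zero maps $\varphi_0,\ldots,\varphi_n\colon E\to B$, positive contractions $s,\tau$ and contractions $v_1,\ldots,v_N$, with the following properties. Here
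\[
k_c=\varphi_c(1),\qquad r=1-s\Big(\tau^2+\sum_ck_c\Big)s.
\]
\begin{enumerate}[label=(M\arabic*)]
\item $\tau^2+\sum_ck_c\leq1+\delta$. The elements $\tau$ and $k_c$ commute up to $\delta$ with $\varphi_{c'}(x)$, for all $c,c'$ and $\|x\|\leq1$.
\item Up to $\eta$, the element $s$ commutes with $F$, $\tau$ and the $k_c$, and $\tau$ commutes with $sFs$. For each $a\in F$ there is $b\in E$ with $k_c\,sas\approx_\eta\varphi_c(b)\approx_\eta sas\,k_c$ for all $c$.
\item Up to $\eta$, each $v_l$ commutes with $F$ and satisfies
\[
v_l^*v_l=r,\quad sv_l=v_l,\quad \tau v_l=0,\quad rv_l=0,\quad k_0v_l=\tfrac lNv_l.
\]
\end{enumerate}
The \emph{letters} of the move are $s$, $\tau$ and the images under the $\varphi_c$ of the matrix units of $E$. Its \emph{outputs of length $\ell$} are the elements $\tau w\tau$, where $w$ is a product of at most $\ell$ factors, each a letter or an element of $sFs$, and at least one factor is taken from $sFs$. The \emph{trivial move} has $s=\tau=1$, $\varphi_c=0$ and $v_l=0$.
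\end{Def}

Informally, the maps $\varphi_c$ approximate one part of $F$, a second part is passed on to the outputs, and the part $r$ is lost. The next lemma recovers the lost part.

\begin{lma}\label{l:Absorb}
For each $N$ there is $\eta_0>0$ with the following property. Let $h,r$ be positive elements of a unital $C^*$-algebra with $h+r\leq1$, and let $v_1,\ldots,v_N$ be contractions. Assume that, up to $\eta_0$,
\[
hr=rh,\quad v_l^*v_l=r,\quad rv_l=0,\quad hv_l=\tfrac lNv_l.
\]
Then there is a unitary $u$ with $uhu^*\approx_{3/N}h+r$. It commutes up to $1/N$ with every contraction that commutes up to $\eta_0$ with $h$, $r$ and all $v_l$, $v_l^*$.
\end{lma}

\begin{proof}
Put $\Delta(\lambda)=\operatorname{diag}(\lambda,\frac1N,\frac2N,\ldots,1)$, with coordinates numbered from $0$. There is a continuous path of unitaries $W\colon[0,1]\to M_{N+1}$ with
\[
W(\lambda)\Delta(\lambda)W(\lambda)^*\approx_{1/N}\Delta(0).
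\]
Indeed, start at $W(0)=1$, and interchange coordinates $l$ and $l+1$ by a rotation while $\lambda$ runs through $[\frac lN,\frac{l+1}N]$.

Suppose first that the relations hold exactly. Let $I$ be the ideal generated by $r$ in the commutative algebra $C^*(1,h,r)$. Let $w_0$ be the support projection of $r$, and let $w_l$ be the polar part of $v_l$. The $w_l$ have source $w_0$ and orthogonal ranges. So $(x_{jl})\mapsto\sum w_jx_{jl}w_l^*$ embeds $M_{N+1}(I)$ in the algebra generated by $h,r,v_1,\ldots,v_N$. On this subalgebra $h$ acts as $\Delta(h)$, and $h+r$ acts as $\Delta(h+r)$. The unitary
\[
u=W(h+r)^*W(h)\in1+M_{N+1}(I)
\]
therefore satisfies $uhu^*\approx_{2/N}h+r$.

Apply this in the universal algebra for the exact relations, and approximate $u$ closely by a $*$-polynomial in the generators. For small $\eta_0$, the unitary part of the same polynomial in the given elements is as required.
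\end{proof}

\begin{Prop}\label{p:Move}
For every $\varepsilon>0$ there are $N$ and $\eta>0$ such that, for every $E$ and $p$, there are $\ell$ and $\delta>0$ with the following property. Let $F\subseteq A$ be a self-adjoint set of at most $p$ contractions. If $F$ has an $(E,N,\eta,\delta)$-move whose outputs of length $\ell$ have a $\delta$-colouring, then $F$ has an $\varepsilon$-colouring.
\end{Prop}

\begin{proof}
Fix $N>100/\varepsilon$. Write $x\sim y$ when $\|x-y\|$ is bounded by a function of $\eta$ and $n$ alone which tends to $0$ with $\eta$. The proof will show how small $\eta$ must be.

Suppose the statement fails for some $E$ and $p$. Take counterexamples with $\ell=i$ and $\delta=1/i$, and pass to an ultrapower $A_\omega$. We obtain a set $F\subseteq A_\omega$ with an $(E,N,\eta,0)$-move. For a contradiction, it suffices to find sequences of data as in Definition~\ref{d:Col} which satisfy its estimates in $A_\omega$ with $\varepsilon/2$.

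\emph{Step 1: the maps into $E$.} At the cost of doubling $\eta$, we may replace $b$ in (M2) by $\psi_c(sas)$, where $\psi_c$ is induced by c.p.c.\ maps $A\to E$. To see this at a finite stage, let $M_q$ be a summand of $E$ on which $\varphi_c$ has norm $\lambda>0$. In some representation of $A$ there is an isometry $V$ on $\mathbb C^q$ with $\varphi_c(x)V=\lambda Vx_q$, where $x_q$ is the $M_q$-component of $x$. By (M2), $\lambda\|V^*sasV-b_q\|\leq\eta$. We take $V^*(\cdot)V$ as the $M_q$-component of $\psi_c$.

\emph{Step 2: the given colourings.} Let $D$ be the unital algebra generated by the letters and $sFs$, and let $J$ be its ideal generated by $sFs$. The colourings of the outputs induce c.p.c.\ maps $\psi_c'\colon A_\omega\to\mathcal M_c$ into ultraproducts of finite dimensional algebras, order zero maps $\varphi_c'\colon\mathcal M_c\to A_\omega$, and positive contractions $k_c'$. They satisfy
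\begin{equation}\label{e:Fine}
\varphi_c'\psi_c'(y)=k_c'y=yk_c',\qquad\sum_ck_c'y=y
\end{equation}
for $y\in\overline{\tau J\tau}$. Apply a diagonal argument to a quasicentral approximate unit of $J$. This gives a positive contraction $e\in A_\omega$ which commutes with $D$ and acts as a unit on $J$, such that \eqref{e:Fine} holds on $C^*(zDz)$, where $z=e\tau$.

We may also assume that, for $y_1,y_2\in C^*(zDz)$, the product $\psi_c'(y_1)\psi_c'(y_2)$ depends only on $y_1y_2$. Indeed, its image under the order zero map $(\varphi_c')^2$ is $(k_c')^2y_1y_2$. Deleting the summands on which $\varphi_c'$ has norm less than $\zeta$ makes $(\varphi'_c)^2$ injective, and affects \eqref{e:Fine} by at most $\zeta\|y\|$. A diagonal argument lets $\zeta$ tend to $0$.

Fix a colour and omit its index. Put $\Psi(x)=\psi'(zxz)$, $w=\Psi(1)$ and $D_0=C^*(1,\varphi(E))$. As $z$ commutes with $D_0$, for $x\in D_0$ and $x'\in D$ we have
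\begin{gather}
\Psi(x)\Psi(x')=w\Psi(xx'),\qquad\Psi(x')\Psi(x)=\Psi(x'x)w,\label{e:Mult}\\
\varphi'\Psi(x)=\varphi'(w)x=x\varphi'(w),\qquad\varphi'(w)=k'z^2.\label{e:Mod}
\end{gather}
In particular, $\Psi$ has order zero on $D_0$.

\emph{Step 3: a projection in $\mathcal M$.} Put $\sigma=\eta^{1/2}$. Choose continuous $f,g\colon[0,1]\to[0,1]$ with $f=1$ on $[\sigma,1]$, $fg=f$ and $g=0$ on $[0,\sigma/4]$. The map $\rho=\Psi\circ f(\varphi)\colon E\to\mathcal M$ has order zero and commutes with $w$. We claim that some projection $P\in\mathcal M$ commutes with $w$ and $\Psi(g(\varphi)(E))$, and satisfies
\begin{equation}\label{e:P}
(1-P)\rho(1)=0,\qquad P\Psi(x)=P\Psi(g(k)x)\quad(x\in D).
\end{equation}

Fix $\zeta>0$. For each summand of $E$, lift $w$ and $\rho(e_{11})$ to commuting sequences by Theorem~\ref{t:Lin}, and take the spectral projections of the second sequence for $(\zeta,\infty)$. Transport the resulting projection to the other diagonal corners by the supporting homomorphism of $\rho$, and add up. We get a projection $P_\zeta\in\mathcal M$ which commutes with $w$ and $\rho(E)$, with
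\[
P_\zeta\rho(1)\geq\zeta P_\zeta,\qquad\|(1-P_\zeta)\rho(1)\|\leq\zeta.
\]
By \eqref{e:Mult}, for $x\in D$ and $b\in E$,
\[
\rho(1)\Psi((1-g(k))x)=0,\qquad\rho(1)\Psi(g(\varphi)(b))=w\rho(b)=\Psi(g(\varphi)(b))\rho(1).
\]
Multiplying by the inverse of $P_\zeta\rho(1)$ in $P_\zeta\mathcal MP_\zeta$ shows that $P_\zeta$ has all the claimed properties, except that the first equality of \eqref{e:P} holds up to $\zeta$. A diagonal argument gives $P$.

\emph{Step 4: merging.} Recall that $\varphi'(Px)=\pi(P)\varphi'(x)$, where $\pi$ is the supporting homomorphism of $\varphi'$. Put $k''=\varphi'(Pw)$, so that $0\leq k''\leq\tau^2$. By \eqref{e:Mod},
\[
k''g(\varphi)(b)=\varphi'\big(P\Psi(g(\varphi)(b))\big)=g(\varphi)(b)k''\qquad(b\in E).
\]
Hence $\varphi''=((k-\sigma)_++k'')g(\varphi)$ is a c.p.c.\ order zero map on $E$.

Let $Q\leq1-P$ be given by the spectral projections for $(\eta,1]$ of a lift of $(1-P)w$. By \eqref{e:Mod} and \eqref{e:P} we have $\varphi'((1-P)w)f(k)=0$. So $\varphi'(Q)$ is orthogonal to $(k-\sigma)_+$, as well as to $k''$. Define
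\[
\Theta(a)=\varphi''(\psi(sas))+\varphi'(Q\Psi(sas)Q).
\]
This map lifts to compositions of a c.p.c.\ map into a finite dimensional algebra with a single c.p.c.\ order zero map. Indeed, cut down the second order zero map at stage $i$ by the function $(t-\zeta_i)_+$, with $\zeta_i\to0$ slowly, and lift $\varphi''$ into the annihilators of the resulting maps.

Let $a\in F$ and $b=\psi(sas)$. Multiplying (M2) by $g(k)/k$, which has norm at most $4/\sigma$, gives $g(k)sas\sim g(\varphi)(b)\sim sas\,g(k)$. By \eqref{e:P} and its adjoint,
\[
P\Psi(sas)\sim P\Psi(g(\varphi)(b))\sim\Psi(sas)P.
\]
By the Schwarz inequality, multiplying $\Psi(sas)$ by $1-P-Q$ on either side gives an element of norm at most $\sigma$. Therefore
\[
\Theta(a)\sim k\,sas+\varphi'\Psi(sas)\sim(k+k'z^2)\,sas.
\]

\emph{Step 5: absorbing $r$.} Restore the indices, and put $h_c=s(k_c+k_c'z^2)s$. By \eqref{e:Fine}, (M1) and (M2), the element $k_c+k'_cz^2$ commutes in the sense of $\sim$ with $s$, $\tau$, all $k_{c'}$ and $sFs$. It follows that
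\[
\Theta_c(a)\sim h_ca\sim ah_c,\qquad\sum_ch_ca\sim(1-r)a,\qquad h_0r\sim rh_0.
\]
Moreover $h_0+r\leq1$, and (M3) gives $h_0v_l\sim\frac lNv_l$ and $ra\sim ar$. For small $\eta$, Lemma~\ref{l:Absorb} applies to $h_0$ and $r$. Replace $\Theta_0$ by $u\Theta_0(\cdot)u^*$ and $h_0$ by $h_0+r$. This is the required colouring.
\end{proof}

\section{Decomposition into castles}\label{s:Castles}

Fix a compact symmetric set $\Gamma\subseteq\G$ containing the units. Let $U$ be its interior and $S\subseteq G$ its finite set of labels. Fix also a compact symmetric neighbourhood $\Gamma_1$ of $\Gamma$ with the same labels. All graphs below are subgraphs of Cayley graphs of quotients of $G$ with respect to $S$, with their own path metrics. Their balls $B(z,u)$ have at most $\vol(u)$ vertices, where $\vol(u)=O(u^d)$ is the growth function of $S$.

\begin{Def}
A \emph{tower of rank $\nu$} consists of subgroups $H_0\leq H$ of $G$, both of rank $\nu$, a relatively open subset $Z$ of $Y=\Fix(H_0)$ on which $H$ acts globally, and a finite set $\Sigma\subseteq G$ such that the sets $\sigma Z$, $\sigma\in\Sigma$, are defined and pairwise disjoint. Its \emph{arrows} are
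\[
(\sigma'+h-\sigma,\sigma x)\qquad(\sigma,\sigma'\in\Sigma,\ h\in H,\ x\in Z).
\]
Its \emph{columns} are the finite sets $(\Sigma+H)x$, $x\in Z$, and its \emph{base} is $Z/H$. A point of the tower is \emph{$j$-deep} if every arrow of $\Gamma^j$ starting at it is an arrow of the tower. A \emph{castle} is a finite family of towers of the same rank with pairwise disjoint closures in $X$.
\end{Def}

The $j$-deep points of a tower form an open subset of $Y$, because $\Gamma^j$ is compact. The base has dimension at most $m$, by (D3).

\begin{lma}\label{l:Carve}
Let $\Delta\geq1$, and let $H_0\leq V\leq G$ with $\mu=[V:H_0]<\infty$. There is $L$ with the following property. Let $C\subseteq\Fix(H_0)$ be nonempty and compact, and suppose that every loop in $\Gamma_1^L$ at a point of $C$ has its label in $V$. Then there are a compact set $C'\subseteq C$ with $\dim(C')<\dim(C)$, and $2d+1$ finite families of disjoint towers in $\Fix(H_0)$, such that each point of $C\setminus C'$ is $\Delta$-deep in one of the towers. Each column is contained in $\Gamma_1^Lx$ for any of its points $x$.
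\end{lma}

\begin{proof}
Choose a multiple $\rho$ of $3\Delta$ so large that, with $L=3\rho\mu$,
\begin{equation}\label{e:Rho}
(1+\rho^{-1/2})^{\rho/(3\Delta)-1}>\mu\vol(\rho),\qquad\vol((2d+1)L)<\rho^{d+1/2}.
\end{equation}
Cover $C$ by open sets $O_1,\ldots,O_k\subseteq X$ so small that every arrow of $\Gamma_1^L$ with both ends in one $O_i$ has its label in $V$. Choose open sets $N_g$, $g\in S$, with
\[
\Gamma\subseteq\bigcup_g\{g\}\times N_g\subseteq\bigcup_g\{g\}\times\overline{N_g}\subseteq\Gamma_1.
\]
The union of the orbits through $C$ has dimension $\dim(C)$. By (D1), we may assume that it meets all $\partial O_i$ and $\partial N_g$ in sets of smaller dimension.

For $x\in Y=\Fix(H_0)$, let $\Omega_x$ be the graph on $\{h\in G/H_0: hx\text{ is defined}\}$ in which $h$ and $h+g$ are joined when $hx\in N_g$. Give $h$ the least \emph{mark} $i$ with $hx\in O_i$, if there is one. A \emph{cluster} is a maximal set of vertices with the same mark which is connected by steps of length at most $3\rho$. It has at most $\mu$ vertices. Otherwise $\mu+1$ of them would be within distance $L$ of each other, and would lie in one coset of $V/H_0$.

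We \emph{carve} a set $R$ of marked vertices as follows. Treat the marks in increasing order, and let $R_*$ be what remains of $R$ when a mark is reached. For each cluster $Q$ with that mark, take the least $u\in\{0,3\Delta,\ldots,\rho-3\Delta\}$ with
\[
|R_*\cap B(Q,u+3\Delta)|\leq(1+\rho^{-1/2})\,|R_*\cap B(Q,u)|.
\]
It exists by \eqref{e:Rho}. Call $R_*\cap B(Q,u)$ a tile, call the rest of $R_*\cap B(Q,u+3\Delta)$ its buffer, and remove both. In the end all of $R$ has been removed, and distinct tiles are more than $3\Delta$ apart. The union $R'$ of the buffers satisfies
\[
|R'\cap B(h,u)|\leq\rho^{-1/2}|R\cap B(h,u+L)|
\]
for all $h$ and $u$. Start with the set of all marked vertices, then carve $R'$, and so on. By \eqref{e:Rho}, nothing is left after $2d+1$ rounds.

In each round, the $\Delta$-neighbourhoods of the tiles are disjoint sets of diameter at most $L$, which we call cells. The construction commutes with moving $x$ along its orbit. Choose a representative $\Sigma_0\ni0$ of each of the finitely many translation classes of cells. Let $H/H_0$ be the stabilizer of $\Sigma_0$ under translation, which is finite. Let $Z$ be the interior in $Y$ of the set of $x$ for which $\Sigma_0$ is a cell of this round in $\Omega_x$, and let $\Sigma\subseteq G$ represent $\Sigma_0$ modulo $H$. Since cells are disjoint, each round gives a family of disjoint towers.

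The tiles and cells which contain $0$ are determined by the marked ball about $0$ of some fixed radius $L'$. Let $C'$ be the set of $x\in C$ for which $\Gamma_1^{L'}x$ meets some $\partial O_i$, $\partial N_g$ or $g\,\partial N_g$. It is compact, and $\dim(C')<\dim(C)$. Near a point $x\in C\setminus C'$, that marked ball is constant. The vertex $0$ lies in a tile of some round, so $x$ is $\Delta$-deep in a tower of that round.
\end{proof}

\begin{Prop}\label{p:Game}
Put $M=(d+1)(m+1)(2d+1)$. For every $\Delta$ there is a procedure with $M$ steps, as follows. In step $i$ we choose a compact set $C_i$ of $\Delta$-deep points of a castle, and are then given an arbitrary open neighbourhood $O_i\subseteq X$ of $C_i$. Whichever neighbourhoods are given, $O_1\cup\dots\cup O_M=X$.
\end{Prop}

\begin{proof}
Let $H_T(x)$ be the group generated by the labels of the loops in $\Gamma_1^T$ at $x$. For fixed $T$ only finitely many groups occur. We define $T_0=0,T_1,\ldots,T_{d+1}$ recursively. Given $T_\nu$, consider the groups $H_{T_\nu}(x)$ of rank $\nu$. Let $V(x)$ be the largest subgroup of $G$ containing $H_{T_\nu}(x)$ with finite index. For each $V$ arising in this way, let $H_0$ be the intersection of the groups $H_{T_\nu}(x)$ with $V(x)=V$. Let $L_\nu$ be at least the constant of Lemma~\ref{l:Carve} for each of these pairs, and put $T_{\nu+1}=T_\nu+4L_\nu$.

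The sets $X^{(\nu)}=\{x:\rank H_{T_\nu}(x)\geq\nu\}$ are closed, $X^{(d+1)}$ is empty, and $X^{(0)}=X$. Suppose that $X^{(\nu+1)}$ has been covered. We cover $X^{(\nu)}$ in $(m+1)(2d+1)$ further steps.

Its uncovered part is compact, and on it $H_{T_{\nu+1}}(x)\subseteq V(x)$. It splits into finitely many compact sets $C_V$ according to the value of $V(x)$. The sets $\Gamma_1^{L_\nu}C_V$ are pairwise disjoint, since $x'\in\Gamma_1^{2L_\nu}x$ implies $H_{T_\nu}(x')\subseteq H_{T_{\nu+1}}(x)$.

Applying Lemma~\ref{l:Carve} at most $m+1$ times gives a chain $C_V\supseteq C_V'\supseteq\dots\supseteq\emptyset$. We cover its terms starting from the smallest, for all $V$ at once. The uncovered part of a term is compact and misses the next smaller term. So it is a union of $2d+1$ compact sets, each $\Delta$-deep in one family of towers. Shrink the towers to small neighbourhoods of the columns through these sets. The families for the different $V$ then combine into $2d+1$ castles.
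\end{proof}

\section{Partial actions on finite sets}\label{s:Finite}

In this section we construct a move on a single column. All constants have to be independent of the column, so we also consider limits of columns.

Let $\Omega$ be a subset of a quotient $G/H$. Its arrows are the pairs $(g,z)$ with $g\in G$ and $z,g+z\in\Omega$. Let $A(\Omega)$ be the $C^*$-algebra of this discrete groupoid. The algebra $C^*(H)$ is central in its multiplier algebra. The representations
\[
\pi_\chi(y)\delta_z=\sum_g\chi(g)y(g,z)\delta_{g+z}\qquad(\chi\in\widehat G)
\]
on $\ell^2(\Omega)$ are jointly faithful. Suppose that a symmetric set of arrows with labels in $S$ is given, called \emph{edges}. A function on arrows has \emph{propagation at most $j$} if it is supported on products of at most $j$ edges.

Fix $j$, $N$, a tolerance $\eta'>0$, and a finite subset of the closed unit disc. A \emph{configuration} is such a graph $\Omega$ together with functions $y_1,\ldots,y_j$ of propagation at most $j$ with values in that finite set.

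We need a slowly varying partition of unity. Put $b(u)=(e^{-\lambda u}-e^{-\lambda R})_+$ and
\[
\xi_w(z)=\frac{b(d(w,z))}{\sum_{w'}b(d(w',z))}\qquad(w,z\in\Omega).
\]
Then $\sum_w\xi_w=1$, and $\xi_w$ is supported in $B(w,R)$. For adjacent $z,z'$,
\[
\sum_w|b(d(w,z))-b(d(w,z'))|\leq(e^\lambda-1)\Big(\sum_wb(d(w,z))+\vol(R+1)e^{-\lambda R}\Big).
\]
Choosing $\lambda$ small and then $R\geq j$ large makes $\sum_w|\xi_w(z)-\xi_w(z')|$ uniformly small. A function $y$ of propagation at most $j$ is a sum of at most $\vol(j)$ weighted translations. So we can fix $\lambda$ and $R$ such that, for all $\Omega$ and all such $y$ with values in the unit disc,
\begin{equation}\label{e:Slow}
\Big\|\sum_w[\xi_w^{1/2},y]^*[\xi_w^{1/2},y]\Big\|^{1/2}\leq\eta'.
\end{equation}

The \emph{pattern} of a vertex $z$ is the isomorphism class of the pointed ball $B(z,2R)$, with its labelled edges and the values of the $y_i$ along its paths. There are finitely many patterns. If two vertices of $\Omega$ have the same pattern, the isomorphism between their balls is a translation.

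\begin{Def}
Let $\chi\in\widehat G$. A \emph{node} is a triple $(q,J,z)$, where $q$ is a finitely supported projection on $\ell^2(\Omega)$, $J\subseteq\Omega$ is finite and $z\in\Omega$. With $f=1-\sum_{w\in J}\xi_w$, we require:
\begin{enumerate}
\item $q\geq1_{B(z,2R)}$, and $f=1$ on $B(z,2R)$;
\item the commutators of $q$ with $f^{1/2}$ and all $f^{1/2}\pi_\chi(y_i)f^{1/2}$ have norm less than $\eta'$.
\end{enumerate}
The pattern of the node is that of $z$. Its \emph{territory} is the $4R$-neighbourhood of $J\cup\supp q$. A \emph{gadget} at $\chi$ is a finite rooted tree of nodes with disjoint territories, in which the children of $(q,J,z)$ are indexed by $J\times\{1,\ldots,N\}$, and the child $(w,l)$ has the pattern of $w$. The pattern of a gadget is that of its root.
\end{Def}

Thus $q$ becomes an approximate direct summand once the weight $1-f$ has been removed, and the children provide the space in which this weight will be absorbed.

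\begin{lma}\label{l:Gadget}
For every $\chi$, each pattern which occurs in a configuration is the pattern of a gadget at $\chi$ in that configuration.
\end{lma}

\begin{proof}
Regard the configuration as a point of a shift space over $\Lambda=G/H$ with finite alphabet, and let $\mathcal X$ be its orbit closure. Identify a pattern with the clopen set of configurations in which $0$ is a vertex with that pattern. Being a gadget is a translation invariant property of a finite window. It therefore suffices to prove the following: if a closed invariant set $\mathcal Y\subseteq\mathcal X$ meets a pattern $\mathcal P$, then some element of $\mathcal Y$ contains a gadget with pattern $\mathcal P$. We argue by induction on the number of patterns which meet $\mathcal Y$.

We may assume that $\mathcal Y$ is minimal among the closed invariant sets meeting $\mathcal P$. Put $\mathcal O=\Lambda(\mathcal Y\cap\mathcal P)$ and $\mathcal Y'=\mathcal Y\setminus\mathcal O$. Then $\mathcal O$ is open in $\mathcal Y$, the action on $\mathcal O$ is minimal, and the inductive hypothesis applies to $\mathcal Y'$. Fix $\Omega\in\mathcal Y\cap\mathcal P$.

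Let $J_0$ be the $3R$-neighbourhood of the set of vertices of $\Omega$ whose pattern misses $\mathcal Y'$, and let $J_1$ be the $R$-neighbourhood of $J_0$. The function $f_0=\sum_{w\in J_0}\xi_w$ is supported in $J_1$ and equals $1$ on $B(0,2R)$. Since $J_1$ is defined by a local rule, it is the set of times at which the orbit of $\Omega$ visits some compact open set $\mathcal Z\subseteq\mathcal O$. Consider the regular representation at $\Omega$ of
\[
D=1_{\mathcal Z}(C_0(\mathcal O)\rtimes\Lambda)1_{\mathcal Z}
\]
on $\ell^2(J_1)$. It is faithful, and its image contains $f_0^{1/2}$ and all $f_0^{1/2}\pi_\chi(y_i)f_0^{1/2}$. The algebra $D$ is nuclear and satisfies the UCT, being a full corner in a crossed product of a commutative algebra by a finitely generated abelian group. It has a faithful tracial state, by Theorem~\ref{t:KMR} and minimality.

Suppose that $D$ contains a nonzero positive compact operator. Its diagonal comes from a nonzero function in $C(\mathcal Z)$ and tends to zero along $J_1$. So some nonempty open set is visited only finitely often. Finitely many translates of that set cover $\mathcal Z$, so $J_1$ is finite, and we put $q=1_{J_1}$. Otherwise we apply Theorem~\ref{t:QD} and make a small perturbation. In both cases we obtain a finitely supported projection $q\geq1_{B(0,2R)}$ whose commutators with the operators above have norm less than $\eta'$.

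Let $J$ be the set of vertices outside $J_0$ within distance $2R$ of $\supp q$. Then $1-\sum_{w\in J}\xi_w$ agrees with $f_0$ within distance $R$ of $\supp q$, so $(q,J,0)$ is a node. The pattern of each $w\in J$ meets $\mathcal Y'$, and hence is the pattern of a gadget in some element of $\mathcal Y'$. That element lies in the orbit closure of $\Omega$ but not in its orbit. So the gadget occurs in $\Omega$ arbitrarily far from $0$. Attach disjoint copies of these gadgets to $(q,J,0)$, one for each element of $J\times\{1,\ldots,N\}$.
\end{proof}

Let $K$ be the closed unit polydisc in $\mathbb C^{j\times j}$. An \emph{input} consists of a finite graph $\Omega$ as above, contractions $y_1,\ldots,y_j\in A(\Omega)$ of propagation at most $j$, and a subset $C\subseteq\Omega$. For $\kappa\in K$ put
\[
F_\kappa=\Big\{\sum_i\kappa_{ki}y_i:1\leq k\leq j\Big\}.
\]
Suppose that a continuous map $x$ from a fixed compact space to $A(\Omega)$ is constructed from each input. We call $x$ \emph{uniform} if, for every $\delta>0$, there are continuous functions $f_1,\ldots,f_u$ and a number $j'$, independent of the input, such that $x\approx_\delta\sum_if_ix_i$ for some contractions $x_i$ of propagation at most $j'$. Sums, products, adjoints and continuous functional calculus preserve uniformity.

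\begin{Prop}\label{p:Wall}
Given $j$, $N$ and $\eta>0$, there are $E$ and $R_2$ such that every input admits a continuous family of $(E,N,\eta,0)$-moves for $F_\kappa$ in $A(\Omega)$, indexed by $(t,\kappa)\in[0,1]\times K$ and trivial at $t=0$, with the following properties.
\begin{enumerate}
\item The letters are uniform. The elements $1-s$, $1-\tau$, $v_l$ and the ranges of the $\varphi_c$ are supported within distance $R_2$ of $C$.
\item $C$ is covered by disjoint connected subgraphs, called \emph{rooms}, each of which meets $C$ and has at most $R_2$ vertices. For $t=1$, the letters and the elements of $sF_\kappa s$ commute with the indicator of each room, and their restrictions lie in the algebra generated by the vertices and edges of that room.
\end{enumerate}
\end{Prop}

\begin{proof}
After a small perturbation, the $y_i$ take values in a fixed finite subset of the disc. Take $\eta'$ small in terms of $\eta$ and $j$, and let $R$ be as above.

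\emph{Step 1: finitely many gadgets.} For a ball $B$, let $H_B\leq H$ be the group generated by the labels of its closed paths. A choice of paths from the centre identifies the algebra generated by $B$ with $M_B\otimes C(\widehat{H_B})$. Up to a diagonal unitary, $\pi_\chi$ becomes evaluation at $\chi|_{H_B}$. So a gadget at $\chi$ whose territories lie in $B$, away from its boundary, gives projections in $M_B\otimes1$ which form a gadget at all nearby characters.

Apply Lemma~\ref{l:Gadget} to the component of a vertex $z$, and use compactness of $\widehat G$. We find a ball about $z$ which contains, for every $\chi$, a gadget with the pattern of $z$. This property depends only on the ball. The pointed configurations form a compact space: each is a subgroup $H\leq G$ together with an $H$-periodic point of a shift space over $G$. Hence one radius $R_1\geq2R$ works for all of them. Call the isomorphism class of $B(z,R_1)$ the \emph{type} of $z$. There are finitely many types.

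For each type $B$, fix a finite partition of unity $(\gamma_\beta)$ on $\widehat{H_B}\times K$, and functions $\alpha_\beta$ with values in $[0,1]$ which equal $1$ on $\supp\gamma_\beta$. Fix a gadget in $B$, with the pattern of the centre, which is valid on $\supp\alpha_\beta$. We take these supports so small that, for each node and each $a\in F_\kappa$, the matrix $qf^{1/2}af^{1/2}q$ varies by at most $\eta'$ over $\supp\alpha_\beta$.

\emph{Step 2: placing them.} Put $\Delta=2R_1+8R$, and let $\epsilon>0$ be small. Repeatedly pick a remaining vertex $z$ of $\Omega$. Take the least $u\in\{0,\Delta,2\Delta,\ldots\}$ such that, for every type, $B(z,u+\Delta)$ has at most $1+\epsilon$ times as many remaining vertices of that type as $B(z,u)$. Remove the remaining part of $B(z,u)$ as a tile, and the rest of the remaining part of $B(z,u+\Delta)$ as its buffer. Below radius $u$, a given type can violate the condition at most $1+\log_{1+\epsilon}\vol(u)$ times. So $u$ is bounded independently of the input. Distinct tiles are more than $\Delta$ apart.

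Let $J_\infty$ be the set of vertices at distance more than $R_1+R$ from all tiles. These are buffer vertices. To each $w\in J_\infty$, each index $\beta$ for its type and each $l\leq N$, assign a vertex of the same type in the tile whose buffer contains $w$. If $\epsilon$ is small, we can keep all assigned vertices more than $2R_1$ apart. Indeed, within a tile treat the types in increasing order of their number of occurrences. When a type occurs $o$ times, the choices made so far exclude at most a fixed multiple of $\epsilon o$ vertices.

Place a copy of gadget $\beta$ in the ball about the assigned vertex. Give its root the \emph{level} $l$, and give every child indexed by $(w',l')$ the level $l'$.

The $(R_1+3R)$-neighbourhoods of the tiles are disjoint. As rooms, take those of their components which meet $C$, together with the remaining points of $C$ as singletons. Keep only the elements of $J_\infty$ within distance $2R$ of a room, and their gadgets.

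\emph{Step 3: the moves.} Give each node two weights $\mu$ and $\lambda$, both functions of $\min\{2t,1\}\alpha_\beta$. Let the weights in one gadget increase from $0$ to $1$ on consecutive subintervals of $[0,1]$, with children before their parent, and with $\mu$ before $\lambda$ at each node. The weights are central in $A(\Omega)$.

A \emph{demand} is a pair $(w,\mu)$ of one of two kinds. Either $w\in J$ for a node with first weight $\mu$, or $w\in J_\infty$ and $\mu=(2t-1)_+\gamma_\beta$. For each $l$, a demand has its own node $(q,J',z)$ of level $l$ with the pattern of $w$. The weight $\lambda$ of this node equals $1$ wherever $\mu\neq0$. Let $T_{w,\mu,l}\in A(\Omega)$ be the translation of $B(w,2R)$ onto $B(z,2R)$ by an element of $G$. Define
\begin{gather*}
r=\sum_{(w,\mu)}\mu\xi_w,\qquad s=(1-r)^{1/2},\qquad v_l=\sum_{(w,\mu)}T_{w,\mu,l}(\mu\xi_w)^{1/2},\\
k_0=\sum_{\text{nodes}}\tfrac lN\lambda q,\qquad k_1=\sum_{\text{nodes}}(1-\tfrac lN)\lambda q,\qquad\tau=(1-k_0-k_1)^{1/2},
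\end{gather*}
where in the second line $l$ is the level of the node. Let $E$ have one summand $qM_Bq$ for each type, index $\beta$, root level and node. Define $\varphi_0$ and $\varphi_1$ by the formulas for $k_0$ and $k_1$, with $q$ replaced by an element of $qM_Bq$. The other $\varphi_c$ are zero.

Condition (M1) is clear. The balls $B(z,2R)$ of different nodes are disjoint, so the five equations in (M3) hold exactly. Since patterns agree, $y_iT_{w,\mu,l}\xi_w^{1/2}=T_{w,\mu,l}y_i\xi_w^{1/2}$. Hence
\[
[v_l,y_i]=\sum_{(w,\mu)}T_{w,\mu,l}\,\mu^{1/2}[\xi_w^{1/2},y_i].
\]
The terms have orthogonal ranges, so the norm is at most $\eta'$ by \eqref{e:Slow}. The same holds for $y_i^*$. Thus $v_l$, $r$ and $s$ almost commute with $F_\kappa$.

Wherever the weight $\lambda$ of a node is nonzero, its weight $\mu$ is $1$, and then $s=f^{1/2}$ within distance $R$ of $\supp q$. There $q$ almost commutes with $s$ and $sF_\kappa s$, and each $qsasq$ is close to a constant matrix. Different nodes contribute orthogonal terms. For small $\eta'$ this gives (M2).

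Each letter is built from boundedly many fixed functions with values in the algebras $M_B\otimes C(\widehat{H_B})$, summed over disjoint copies of $B$, and from the sums of the $\xi_w$ over vertices $w\in J_\infty$ of one type, multiplied by $(2t-1)_+\gamma_\beta$. This gives (1). For (2), let $t=1$. Then $s$ commutes with all vertex projections. Within distance $R$ of the rooms, it vanishes at every vertex which is more than $R_1+2R$ from the tiles. Finally, the ball carrying a gadget either lies in one room or misses all rooms.
\end{proof}

\begin{Cor}\label{c:Model}
Consider the inputs for which $H$ has rank $\nu$, and fix $\ell$ and $\eta_1>0$. There are a finite dimensional algebra $E_1$ and, for each output $x$ of length $\ell$, a function $\hat x\colon K\to C(\T^\nu)\otimes E_1$, continuous and independent of the input, with the following property. Every input admits a $*$-homomorphism $\Phi\colon C(\T^\nu)\otimes E_1\to A(\Omega)$ such that each $\Phi(b)$ is uniform, $\Phi(1)$ is the indicator of the union of the rooms, and
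\[
x(1,\kappa)\Phi(1)=\Phi(1)x(1,\kappa)\approx_{\eta_1}\Phi(\hat x(\kappa))\qquad(\kappa\in K).
\]
\end{Cor}

\begin{proof}
As labelled graphs, the rooms have finitely many shapes. The algebra of a shape is $M_q\otimes C^*(H')$ with $\rank H'\leq\nu$. So it is a quotient of $C(\T^\nu)\otimes E'$ for some finite dimensional $E'$. By uniformity, the restrictions of the tuple of outputs to rooms of a given shape form a totally bounded set of functions on $K$. Choose a finite $\eta_1$-net in this set and lift it. Let $E_1$ have one summand $E'$ for each shape and net point, and map that summand diagonally into the rooms assigned to it.
\end{proof}

\section{Partial actions with recurrent points}\label{s:Rec}

In this section $G$ acts partially on a second countable locally compact Hausdorff space $W$ with $\dim(W)\leq m$. Later $W$ will be an open subset of the base of a tower. A compact subset of $W$ is \emph{thin} if it meets all orbits in a bounded number of points. We start with a general position argument of the kind used in \cite{Li}.

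\begin{lma}\label{l:Generic}
Let $D\subseteq W$ be compact, and let $W_0\subseteq W$ be $\sigma$-compact of dimension at most $k\geq 0$. For a generic $f\in C(D,\R^u)$, the sets $f_i^{-1}(\Z)$ are thin, and no point of $W_0$ lies in more than $k$ of them.
\end{lma}

\begin{proof}
The $(m+1)$-tuples of distinct points of $D$ in a common orbit are covered by countably many families $(g_0p,\ldots,g_mp)$, $p\in T$, where $T$ is compact and the sets $g_jT\subseteq D$ are disjoint. By (D2) and Tietze's theorem, it is an open dense condition on $f$ that $p\mapsto(f_i(g_jp))_j$ misses $\Z^{m+1}$ on $T$. The same argument applies to any $k+1$ coordinates of $f$ on a compact subset of $W_0\cap D$. Now use Baire's theorem.
\end{proof}

\begin{lma}\label{l:Match}
Let $B$ be thin, and let $\mathcal O_1,\ldots,\mathcal O_u$ be open sets of arrows. Suppose that, for each $i$ and $p\in B$, the arrows of $\mathcal O_i$ starting at $p$ have infinitely many ranges. Then for each $i$ there are finitely many compact sets $\{g\}\times Z\subseteq\mathcal O_i$ such that the interiors of the sets $Z$ cover $B$. The images $gZ$, taken over all $i$, can be made pairwise disjoint.
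\end{lma}

\begin{proof}
It suffices to cover $B$ by compact sets $Z\subseteq B$ with disjoint images, and then thicken them. Suppose that $B$ meets each orbit in at most $c$ points, and put $M'=cu(m+1)^2+1$. For each $i$, choose a finite closed cover of $B$ of multiplicity at most $m+1$, such that every member $T$ has elements $g_1,\ldots,g_{M'}$ with $\{g_j\}\times T\subseteq\mathcal O_i$ and with the $g_jT$ disjoint.

We treat all these sets $T$ one after another, replacing each by a closed cover of multiplicity at most $m+1$. The images chosen so far then meet each orbit in fewer than $M'$ points. So every $p\in T$ has a $j$ for which $g_jp$ avoids them. This gives an open cover of $T$ indexed by $j$. Shrink it to a closed cover $(Z_j)$ of multiplicity at most $m+1$, and use $g_j$ on $Z_j$.
\end{proof}

Below, $G$ acts on $W\times\T^\nu$ through the first coordinate.

\begin{Prop}\label{p:Weights}
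Fix $\nu\geq0$, $N$, $\eta>0$ and a compact metric space $K$. There are a finite set $I\subseteq K\times\T^\nu$ and a compact set $\mathcal K\subseteq C(\T^\nu)$ with the following property.

Suppose that the points of $W$ which are isolated in their orbits lie in a $\sigma$-compact set $W_0$, where $\dim(W_0)\leq n-\nu$ if $\nu\leq n$, and $W_0=\emptyset$ if $\nu>n$. Let $\kappa\colon W\to K$ be continuous, and let $\vartheta\in C_c(W,[0,1])$. Then there are functions $k_{c,i}\in C_c(W\times\T^\nu)_+$, for $0\leq c\leq n$ and $i\in I$, such that the following hold with $k_c=\sum_ik_{c,i}$ and $k=\sum_ck_c$.
\begin{enumerate}
\item $k\leq1$, and $k_{c,i}(p,\cdot)\in\mathcal K$ for all $p$.
\item $k_{c,i}k_{c,i'}=0$ for $i\neq i'$. If $k_{c,i}(p,\chi)>0$, then $(\kappa(p),\chi)$ is within $\eta$ of $i$.
\item For each $l\in\{1,\ldots,N\}$, the function $\vartheta(1-k)$ is a finite sum of functions $f_\alpha\in C_c(W\times\T^\nu)_+$. For each $\alpha$, some $g_\alpha\in G$ is defined on $\supp f_\alpha$ and changes $\kappa$ by less than $\eta$ there. The sets $g_\alpha\supp f_\alpha$ are disjoint, and on them $k=1$ and $k_0=l/N$.
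\end{enumerate}
\end{Prop}

\begin{proof}
Let $I$ be a fine net. Each $k_c$ will be a sum of disjointly supported pieces on which $(\kappa(p),\chi)$ is nearly constant. Giving each piece a nearby index $i\in I$ then yields (2). The slices $k_{c,i}(p,\cdot)$ will be built from finitely many fixed functions and boundedly many parameters in $[0,1]$, which yields $\mathcal K$.

Given $M'$, choose $M'$ translates of a fine cubical grid in $\T^\nu$ such that each point lies on the walls of at most $\nu$ of them. Choose $h_j\colon\T^\nu\to[0,1]$ vanishing near the walls of the $j$-th grid, such that each point lies in at most $\nu$ of the sets $\supp(1-h_j)$. Let $(\gamma_\beta)$ be a finite partition of unity on $\T^\nu$, made of $\nu+1$ families with disjoint supports. Take it so fine that each $\supp\gamma_\beta$ meets at most $\nu$ of the sets $\supp(1-h_j)$. The other indices $j$ are called \emph{good} for $\beta$. Put $D=\supp\vartheta$, and let $D'$ be a compact neighbourhood of $D$.

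\emph{Case 1: $\nu\leq n$.} Use $M'=n+1$ grids, indexed by the colours. By Lemma~\ref{l:Generic}, we can choose maps $f^{(0)},\ldots,f^{(n)}\colon D'\to\R^u$ with the following properties. The map $\kappa$ is nearly constant on the preimage of each unit cube. The set $Z_c$ where some coordinate of $f^{(c)}$ is an integer is thin. The set $B$ of points of $D$ which lie in more than $n-\nu$ of the $Z_c$ misses $W_0$.

Every $p\in B$ is a limit of other points of its orbit. So infinitely many of these lie in $\operatorname{int}(D')\setminus\bigcup_cZ_c$ and have $\kappa$-value close to $\kappa(p)$. Apply Lemma~\ref{l:Match} to such arrows, with one index for each pair $(\beta,l)$. Let $R_{\beta,l}$ be the union of the images for that pair. Let $O$ be an open neighbourhood of $B$ whose closure is covered, for every pair, by the interiors of the domains.

Choose $b_c\in C_c(\operatorname{int}(D')\setminus Z_c,[0,1])$, equal to $1$ near all $R_{\beta,l}$, such that at each point of $D\setminus O$ at least $\nu+1$ of the $b_c$ equal $1$. Put
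\[
k_c^\circ=\frac{b_ch_c}{\max\{1,\sum_{c'}b_{c'}h_{c'}\}},
\]
split into pieces according to the cubes in $\R^u$ and in $\T^\nu$. These functions sum to $1$ over $D\setminus O$.

We modify them on small disjoint neighbourhoods of the sets $R_{\beta,l}\times\supp\gamma_\beta$. Pick a colour $c$ which is good for $\beta$. Take bump functions $a,a'$ with $a=1$ on this set and $a'a=a$, supported where $b_ch_c=1$. Each is to be the product of a function on $W$ and a fixed function on $\T^\nu$. Multiply all weights by $1-a'$. Then add $a'-a$ to colour $c$, add $\frac lNa$ to colour $0$, and add $(1-\frac lN)a$ to colour $1$. All three additions receive the index in $I$ which $k_c^\circ$ has at that point. This preserves (2).

Now $k=1$ and $k_0=l/N$ on $R_{\beta,l}\times\supp\gamma_\beta$, and $\vartheta(1-k)$ is supported over $\overline O$. To get (3), split this function by the $\gamma_\beta$, and then by a partition of unity subordinate to the domains for $(\beta,l)$.

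\emph{Case 2: $\nu>n$.} Use $M'=(\nu+2)(2N+1)\nu$ grids, divided into $\nu+2$ groups of equal size. Assign one group to each family of the $\gamma_\beta$, and call the last group spare.

The relatively compact sets with thin boundary form a ring, which contains a base by Lemma~\ref{l:Generic}. No point is isolated in its orbit. So we can cover $D'$ by open sets $Z_1,\ldots,Z_u$ from this ring, with elements $0=g_{i,1},\ldots,g_{i,M'N}$ defined on $\overline{Z_i}$, such that for each $i$ the sets $g_{i,j}\overline{Z_i}$ are disjoint and $\kappa$ is nearly constant on their union.

For $i=1,\ldots,u$ in turn, select all tuples $(g_{i,j}p)_j$, $p\in Z_i$, which are disjoint from the tuples selected earlier. If a point of $\bigcup_iZ_i$ lies in no selected tuple, then its own tuple meets a selected one. Attach the point to the selected tuple found first, in the order of the indices. We obtain disjoint finite sets, called bunches, which cover $D'$. Each has at least $M'N$ points, and $\kappa$ is nearly constant on it. Sorting the bunches by the group elements involved arranges them into finitely many stacks $g_1Z,\ldots,g_oZ$. All these floors are disjoint and belong to the ring, and the $g_j$ are defined on $\overline Z$.

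Give each floor a role $(j,l)$, with $j\leq M'$ and $l\leq N$, so that in each stack every role occurs $q$ or $q+1$ times, for some $q\geq1$. Let $B$ be the thin set of points of $D$ on the boundary of some floor. Every $p\in B$ has infinitely many points of its orbit nearby which are interior to floors. Their bunches consist of interior points and contain every role. By Lemma~\ref{l:Match}, for each pair $(\beta,l)$ we can move a neighbourhood of $B$ into the interiors of floors with roles $(j,l)$, where $j$ is spare and good for $\beta$. All images are disjoint, and $\kappa$ changes by less than $\eta$.

Choose $O$ as in Case 1, and a compact neighbourhood $D''$ of $D\setminus O$ inside the interiors of the floors. Choose $b\in C_c(W,[0,1])$, supported in these interiors, which equals $1$ on the images above and on all bunches meeting $D''$. On a floor with role $(j,l)$ put
\[
k_0=\tfrac lN\,bh_j,\qquad k_1=(1-\tfrac lN)\,bh_j,
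\]
and let the other colours vanish.

Split $\vartheta(1-k)$ into a part supported over $O$ and a part supported over $D''$. Treat the first as in Case 1. Multiply the second by $\gamma_\beta$. In a given stack, the result is nonzero on at most $\nu N(q+1)\leq2\nu Nq$ floors. At least $2\nu Nq$ floors of the stack have a role $(j,l)$, where $j$ is good for $\beta$ and lies in the group assigned to the family of $\beta$. Map the former floors injectively to the latter. This proves (3).
\end{proof}

\section{General partial actions}\label{s:General}

We first explain how to lift a move from a closed invariant set.

\begin{lma}\label{l:Lift}
Let $Y\subseteq X$ be invariant, and let $q\colon A\to B=C(\overline Y)\rtimes G$ be the quotient map. There are functions $\lambda_i\in C(X,[0,1])$, equal to $1$ on $\overline Y$, and a unital $*$-homomorphism
\[
\{(a,b)\in A\oplus C([0,1],B):b(0)=q(a)\}\longrightarrow A_\omega
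\]
which sends $(a,q(a))$ to $a$, and sends $(0,f\otimes q(a))$ to $(f(\lambda_i)a)_i$ for $f\in C_0(0,1]$. Consequently, a path of $(E,N,\eta/2,0)$-moves for $q(F)$ which starts at the trivial move gives, for every $\delta>0$, an $(E,N,\eta,\delta)$-move for $F$.
\end{lma}

\begin{proof}
Choose $(1-\lambda_i)$ to be a quasicentral approximate unit of $\ker q$ inside $C_c(X\setminus\overline Y)$. Then $(\lambda_i)_i$ commutes with $A$ and annihilates $\ker q$, which gives the homomorphism. A path as in the statement is a move for $F$ in its domain. Push it forward to $A_\omega$, lift it to a sequence, and take a suitable term.
\end{proof}

Fix a castle. Let $P$ be the disjoint union of its bases, and let $\pi$ be the projection onto $P$. A \emph{template of order $j$} is a continuous function on the arrows of the castle which vanishes outside $U^j$ and restricts to a contraction on each column. Let $F=\{a_1,\ldots,a_j\}$ be a self-adjoint set of contractions in $C_c(U^j)$; repetitions are allowed. We say that $F$ is \emph{spanned} by templates $y_1,\ldots,y_j$ of order $j$ if there is a continuous map $\kappa$ from $P$ to the polydisc $K\subseteq\mathbb C^{j\times j}$ such that
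\[
a_k=\sum_i(\kappa_{ki}\circ\pi)\,y_i
\]
on all arrows with $j$-deep source. We say that $F$ \emph{vanishes at $x$} if its elements vanish on all arrows with source $x$.

The order of the quantifiers in the next proposition matters. The new templates and the cover are chosen before $F$ and $D$.

\begin{Prop}\label{p:Level}
For all $j$ and $\varepsilon>0$ there are $j'\geq j$ and $\varepsilon'>0$ with the following property. Let $C$ be a compact set of $3j'$-deep points of a castle, and let $y_1,\ldots,y_j$ be templates of order $j$. Then there are templates $y_1',\ldots,y_{j'}'$ of order $j'$ and an open cover $\mathcal W$ of $\pi(C)$ such that the following holds.

Let $F$ be spanned by the $y_i$. Let $D\subseteq\pi(C)$ be a finite disjoint union of compact sets, each contained in a member of $\mathcal W$. Then there is a set $F'$, spanned by the $y_i'$, such that:
\begin{enumerate}
\item if $F'$ has an $\varepsilon'$-colouring, then $F$ has an $\varepsilon$-colouring;
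\item $F'$ vanishes on a neighbourhood in $X$ of $C\cap\pi^{-1}(D)$;
\item if $F$ vanishes on $\Gamma^{j'}x$, then $F'$ vanishes at $x$.
\end{enumerate}
\end{Prop}

\begin{proof}
We make two moves. Their constants are fixed first. For the first move, use Proposition~\ref{p:Move} to choose $N$ and $\eta$, Proposition~\ref{p:Wall} (with $\eta/4$) to choose $E$, and Proposition~\ref{p:Move} again to choose $\ell$ and $\delta$. This determines how accurately its outputs must be coloured. For the second move, use Proposition~\ref{p:Move} in the same way, with the algebra $\bigoplus_{i\in I}E_1$ supplied by Corollary~\ref{c:Model} and Proposition~\ref{p:Weights}. Do this for each rank $\nu\leq d$. None of these choices depends on the castle. Below, ``bounded'' means bounded in terms of them, and $j'$ is larger than all bounds that occur.

\emph{Step 1: extending from one column.} Let $p\in\pi(C)$ belong to a tower $(H_0,H,Z,\Sigma)$ of rank $\nu$. Put $Y=\Fix(H_0)$, and let $q\colon A\to B$ be as in Lemma~\ref{l:Lift}. Choose $x\in Z$ over $p$, with stabilizer $H_x$ in $H$. The column over $p$ is a finite set $\Omega\subseteq G/H_x$. Its arrows, in the sense of Section~\ref{s:Finite}, are the arrows of the tower over $p$. Take those in $U$ as edges.

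Let $Z_x$ be a small $H_x$-invariant open neighbourhood of $x$ in $Z$. Then $W=Z_x/H_x$ is a neighbourhood of $p$ in $P$. Extending each arrow of $\Omega$ with constant label gives a $*$-homomorphism
\[
\iota\colon C_0(W)\otimes A(\Omega)\to B.
\]
Since $G$ is abelian, the restriction of $\theta$ to $Z_x$ descends to a partial action on $W$, and
\begin{equation}\label{e:Cov}
u_g\,\iota(f\otimes b)=\iota\big((f\circ\theta_{-g})\otimes b\big)u_g
\end{equation}
whenever $f$ is supported in the domain of $g$. The set $Z_x$ is open in the invariant set $Y$. So a point of $W$ which is isolated in its orbit comes from $\bigcup_{k\geq\nu}X_k$. By Proposition~\ref{p:Lower}, (D3) and the definition of $n$, every open subset of $W$ satisfies the hypothesis of Proposition~\ref{p:Weights}.

Restrict the $y_i$ to the $j$-deep points of $\Omega$. Together with $C\cap\Omega$ they form an input, to which we apply Proposition~\ref{p:Wall} and Corollary~\ref{c:Model}. Shrink $W$ so that the following hold over it. The extended edges lie in $U$. The extensions of the vertices within distance $j'$ of $C\cap\Omega$ are $2j'$-deep. The extended rooms contain $C\cap\pi^{-1}(W)$. Along the extended arrows, the $y_i$ are as close to constant as the two moves require.

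\emph{Step 2: the cover and the templates.} By (D2), refine these sets $W$ to a finite open cover $\mathcal W$ of $\pi(C)$ which consists of $m+1$ families with disjoint closures. For each member, fix a bump function which equals $1$ on it and is supported in the corresponding $W$. Keep the supports within one family disjoint.

By uniformity, the letters from Proposition~\ref{p:Wall} can be approximated, to any accuracy fixed in advance, by combinations of boundedly many contractions $x_i\in A(\Omega)$ of bounded propagation. The same is true of the elements $\Phi(h\otimes e)$, where $e$ is a matrix unit and $h$ ranges over a fixed compact subset of $C(\T^\nu)$. For each $i$ and each family, apply $\iota$ to the bump functions tensored with the $x_i$, and sum over the family. This gives boundedly many templates. Let the $y_i'$ be the products of bounded length of these templates, the $y_i$, their adjoints and $1$. List each product a bounded number of times, so that bounded coefficients can be split into coefficients of modulus at most $1$.

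\emph{Step 3: the first move.} Let $F$, $\kappa$ and $D$ be given. For each piece of $D$, choose a function $b\colon P\to[0,1]$, compactly supported in its member of $\mathcal W$ and equal to $1$ on an open neighbourhood $W'$ of the piece. Keep these supports disjoint. Evaluate the family of Proposition~\ref{p:Wall} at $(tb(\cdot),\kappa(\cdot))$, apply $\iota$, and combine the pieces. Elements of $q(F)$ act at $2j$-deep points, from either side, as the corresponding combinations of templates. So we obtain a path of moves for $q(F)$ which starts at the trivial move and satisfies (M1) exactly. Lift it by Lemma~\ref{l:Lift}.

The lift is supported in any prescribed neighbourhood of a compact set of $2j'$-deep points. The towers have disjoint closures. Hence the lifts for different towers are orthogonal, and remain so after multiplication by elements of $C_c(U^{j'})$. They combine into one move for $F$.

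Now approximate its letters. By the formula in Lemma~\ref{l:Lift}, we can choose approximants in $C_c(U^{j''})$, with $j''$ bounded, whose restrictions to the castle are combinations of the templates from Step 2 with bounded coefficients in $C_b(P)$. We choose them compatibly with adjoints. Let $F_1$ be the set of outputs formed with these approximants, multiplied by $\frac12$. A sufficiently accurate colouring of $F_1$ gives an $\varepsilon$-colouring of $F$, by Proposition~\ref{p:Move}.

\emph{Step 4: the second move.} For a piece of $D$, let
\[
\Phi'=\iota\circ(\mathrm{id}\otimes\Phi)\colon C_0(W'\times\T^\nu)\otimes E_1\to B.
\]
Each element of $q(F_1)$ acts on the image of $\Phi'$, from either side, approximately as the corresponding function $(p,\chi)\mapsto\frac12\hat x(\kappa(p))(\chi)$. Choose $\vartheta\in C_c(W',[0,1])$ equal to $1$ near the piece. Apply Proposition~\ref{p:Weights} to $W'$, with a tolerance adapted to the moduli of continuity of the $\hat x$. Define $s=1$ and
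\begin{gather*}
\varphi_c\big((e_i)_{i\in I}\big)=\sum_i\Phi'(k_{c,i}\otimes e_i),\qquad\tau^2=1-\Phi'\big(k+\vartheta(1-k)\big),\\
v_l=\sum_\alpha u_{g_\alpha}\Phi'(f_\alpha^{1/2}).
\end{gather*}
Then $r=\Phi'(\vartheta(1-k))$, and (M1) holds exactly. Condition (M2) follows from Proposition~\ref{p:Weights}(2), using the values of $\frac12\hat x$ at the points of $I$. By Proposition~\ref{p:Weights}(3) and \eqref{e:Cov}, the five equations in (M3) hold exactly. The terms of $v_l$ have orthogonal ranges and nearly preserve $\kappa$, so $v_l$ almost commutes with $q(F_1)$.

This move is connected to the trivial one: first scale the $k_{c,i}$ up from $0$ with $r=v_l=0$, and then scale up $r$ and the $v_l$. Combine the pieces, lift and approximate as in Step 3. Let $F'$ be the resulting set of outputs, multiplied by $\frac12$. It is spanned by the $y_i'$, and (1) follows from Proposition~\ref{p:Move}. Every element of $F'$ is a product of boundedly many elements of bounded propagation, one of which belongs to $F$. This gives (3).

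For (2), approximate $1-\tau$ by taking Fej\'er means in the variable $\chi$. Where $\vartheta=1$, the approximant of $\tau$ then still vanishes on the extended rooms. These contain a neighbourhood in $Y$ of the compact set $C\cap\pi^{-1}(D)$. By continuity, we can make the lifted approximant vanish on a neighbourhood of this set in $X$, with an arbitrarily small error and without changing it on the castle. Every output begins and ends with this approximant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Main}]
The lower bound is Proposition~\ref{p:Lower}. Let $F\subseteq C_c(\G)$ be a finite self-adjoint set of contractions, and let $\varepsilon>0$. Choose $\Gamma$ with $F\subseteq C_c(U)$, and let $M$ be as in Proposition~\ref{p:Game}. Starting from $(|F|,\varepsilon)$, iterate the assignment $(j,\varepsilon)\mapsto(j',\varepsilon')$ of Proposition~\ref{p:Level} exactly $M(m+1)$ times. Let $\Delta$ be the sum of all the values of $j$ obtained.

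We run the procedure of Proposition~\ref{p:Game} with depth $4\Delta$, and replace the current finite set $m+1$ times in each step. Call $x\in X$ \emph{cleared} if one of the finite sets produced so far vanishes on a neighbourhood of $\Gamma^\Delta x$. The cleared points form an open set, because $\Gamma^\Delta$ is compact. By Proposition~\ref{p:Level}(3), the final set will vanish at every cleared point.

Suppose that the procedure names a compact set $C$ in a castle. Then $C^+=\Gamma^\Delta C$ is a compact set of $3\Delta$-deep points, and $\pi(C^+)=\pi(C)$. The current finite set is spanned by its own restrictions to the castle. Starting from these templates, apply the first assertion of Proposition~\ref{p:Level} to $C^+$, $m+1$ times in succession. This gives lists of templates and covers $\mathcal W_0,\ldots,\mathcal W_m$ of $\pi(C)$.

Only now do we choose the sets $D$. By (D2), write $\pi(C)=D_0\cup\dots\cup D_m$, where each $D_i$ is a finite disjoint union of compact sets subordinate to all of these covers. Apply the second assertion of Proposition~\ref{p:Level} with $D_0,\ldots,D_m$ in turn. If $x\in C$ and $\pi(x)\in D_i$, then $\Gamma^\Delta x\subseteq C^+\cap\pi^{-1}(D_i)$, so $x$ is cleared. The set of cleared points is thus an open neighbourhood of $C$, and we return it to the procedure.

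After $M$ steps every point is cleared. The final set is then $\{0\}$, which has colourings of any accuracy. By Proposition~\ref{p:Level}(1), $F$ has an $\varepsilon$-colouring. Hence $\dimnuc(A)\leq n$. The last assertion of the theorem holds because a separable algebra has nuclear dimension zero exactly when it is AF.
\end{proof}

\section{Partial automorphisms and examples}\label{s:Cor}

In this section $X$ is second countable, locally compact, Hausdorff and finite dimensional, and $\dim(\emptyset)=-1$. A periodic orbit is finite, hence discrete. So for $G=\Z$ the theorem takes the following form.

\begin{Cor}\label{c:Z}
Let $\theta$ be a partial automorphism of $X$, or any partial action of $\Z$. Let $X_{\mathrm{per}}$ be the set of periodic points, and let $X_0$ be the set of nonperiodic points which are isolated in their orbits. Unless the crossed product is AF,
\[
\dimnuc(C_0(X)\rtimes_\theta\Z)=\max\{1,\ \dim(X_0),\ \dim(X_{\mathrm{per}})+1\}.
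\]
In all cases $\dimnuc(C_0(X)\rtimes_\theta\Z)\leq\dim(X)+1$.
\end{Cor}

For comparison, \cite{Ge} gives the bound $4$ for zero-dimensional spaces, and $21$ for one-dimensional graphs. These become $1$ and $2$.

\begin{Cor}
For every partial action of a countable abelian group $G$ on $X$,
\[
\dimnuc(C_0(X)\rtimes_\theta G)\leq\max\Big\{1,\ \dim(X)+\sup_{x\in X}\rank G_x\Big\}.
\]
In particular, the nuclear dimension is at most $\dim(X)+d$ for $G=\Z^d$ with $d\geq1$, and at most $\max\{1,\dim(X)\}$ if the action is free.
\end{Cor}

\begin{proof}
The crossed product is the direct limit of the crossed products by the finitely generated subgroups of $G$. Apply Theorem~\ref{t:Main} to each of them.
\end{proof}

The trivial action of $\Z^d$ attains the bound $\dim(X)+d$. We end with two examples in which the action is not global.

\begin{Exl}
Let $X=\N\cup\{\infty\}$. The partial action of $\Z$ by translation gives the Toeplitz algebra, and Corollary~\ref{c:Z} recovers the value $1$ of \cite{BW}.

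Extend it to $\Z^2$ by letting $(k,l)$, for $l\neq0$, act as translation by $k$ on the finite points where this is defined. The resulting groupoid is that of the graph with two vertices, a loop at each, and one edge between them. This is one of the two smallest graphs whose nuclear dimension is left open in \cite{EFS}. Both orbits are discrete, with stabilizers of rank one. So the nuclear dimension is $1$.
\end{Exl}

\end{document}
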